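\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}

\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}

\DeclareMathOperator{\CM}{CM}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\sHom}{\underline{\Hom}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cO}{\mathcal{O}}
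\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cQ}{\mathcal{Q}}

\begin{document}

\title[Finite and countable Cohen--Macaulay type]{Rings of finite or countable Cohen--Macaulay type in dimension at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete Cohen--Macaulay local ring of dimension at least four is a hypersurface if its exact category of maximal Cohen--Macaulay modules is of finite type. The same holds for countable type when the residue field is uncountable. The bound on the dimension is sharp. Over the complex numbers this classifies the rings of finite and of countable Cohen--Macaulay type in every dimension at least four. In these dimensions it also answers a question of Huneke and Leuschke and gives the second Brauer--Thrall theorem for isolated singularities.
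\end{abstract}

\maketitle

\section{Introduction}
An idempotent complete exact category is of {\em finite type} if it has an additive generator. For module categories of artin algebras this is the setting of Auslander's correspondence \cite{Au}, which describes such a category by the endomorphism ring of a generator. Henrard, Kvamme and van Roosmalen \cite{HKR} extended the correspondence to all exact categories, and Ebrahimi and Nasr-Isfahani \cite{EN} did the same for its higher version, due to Iyama \cite{I2}. In these extensions the endomorphism ring is replaced by a category of functors. One gets back a ring when there is an additive generator, and the correspondences do not tell us when this happens.

After module categories, the main example is the exact category $\CM(R)$ of maximal Cohen--Macaulay modules over a commutative Cohen--Macaulay local ring $R$. The ring $R$ has {\em finite} (resp., {\em countable}) {\em CM type} if $\CM(R)$ has finitely (resp., at most countably) many indecomposable objects up to isomorphism. Let us recall what is known for complete local rings with coefficient field $\mathbb{C}$. In dimension two, the rings of finite CM type are the quotient singularities, by work of Herzog, Auslander and Esnault (see \cite{LW, Y}). Herzog \cite{He} proved that Gorenstein rings of finite CM type are hypersurfaces. Kn\"orrer \cite{Kn} and Buchweitz, Greuel and Schreyer \cite{BGS} classified the hypersurfaces of finite and of countable CM type.

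In dimension at least three, two non-Gorenstein rings of finite CM type are known. They are the Veronese ring $\mathbb{C}[[x^2,xy,xz,y^2,yz,z^2]]$ and the scroll of type $(2,1)$. Both have dimension three and both were found by Auslander and Reiten \cite{AR}, who showed that there are no further examples among invariant rings and scrolls. Eisenbud and Herzog \cite{EH} showed that there are no further standard graded examples. Whether a non-Gorenstein example exists in any dimension greater than three has been an open problem since the 1980s; see \cite{Sch} and \cite[Chapter 16]{LW}.

Less is known about countable type. Huneke and Leuschke \cite{HL2} proved that the singular locus has dimension at most one, and asked whether a complete isolated singularity of countable CM type has finite CM type. Huneke and Vraciu \cite{HV} obtained weak forms of the Gorenstein property from countable CM type. Stone \cite{St} treated some standard graded cases, and recorded the conjecture that Gorenstein rings of countable CM type are hypersurfaces.

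We settle the classification in all dimensions greater than three. No assumption is made on gradings, on the characteristic, or on the class of the canonical module.

\begin{theoremA}[Theorem \ref{thA}]
Let $R$ be an excellent Cohen--Macaulay local ring with a canonical module, for instance a complete Cohen--Macaulay local ring, and let $\dim R\geq4$. Assume one of the following:
\begin{itemize}
\item[(1)] $R$ has finite CM type.
\item[(2)] $R$ has countable CM type and its residue field is uncountable.
\end{itemize}
Then $R$ is a hypersurface.
\end{theoremA}

Thus over $\mathbb{C}$, in dimension at least four, the complete singular rings of finite CM type are the simple singularities, and the only other complete singular rings of countable CM type are $A_\infty$ and $D_\infty$ (Corollary \ref{class}). The examples of Auslander and Reiten show that the bound on the dimension cannot be lowered. The theorem contrasts with the higher theory: by \cite{I1}, $\CM(R)$ has a $(d-1)$-cluster tilting object for every isolated quotient singularity of dimension $d$.

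Theorem A follows from a result on families of modules of a fixed rank.

\begin{theoremB}[Theorem \ref{thB}]
Let $R$ be an excellent normal Cohen--Macaulay local ring with a canonical module and with infinite residue field $k$. If $\dim R\geq4$ and $R$ is not a hypersurface, then for some integer $e$ there are at least $|k|$ isomorphism classes of indecomposable maximal Cohen--Macaulay $R$-modules of rank $e$.
\end{theoremB}

For $\dim R\geq 4$ over $\mathbb{C}$ we obtain a positive answer to the question of Huneke and Leuschke, and the second Brauer--Thrall theorem for isolated singularities (Corollary \ref{BT}). We make no claim about these two problems in dimension at most three.

The main task is to prove that a ring with few modules is Gorenstein. Over such a ring, a linear family of conflations has a general member whose kernel does not move to first order. This is a version of the familiar Kodaira--Spencer principle. We apply it to three families built from the canonical module $\omega$. They produce sections of $\omega$, of $\omega^{-1}$ and of a negative power of $\omega$ with no common zero on the punctured spectrum, and a depth argument shows that this forces $\omega$ to be free. For the third family we need the vanishing theorem of Grauert--Riemenschneider in characteristic zero, and that of Bhatt in the other characteristics.

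Section 2 contains the facts we use about Cohen--Macaulay modules, including the vanishing theorem. In Section 3 we study families of conflations and treat the first two families. In Section 4 we treat the third and prove the Gorenstein property. In Section 5 we pass from Gorenstein rings to hypersurfaces and deduce Theorems A and B.

\subsection{Notation}
Local rings are commutative and noetherian, with the exception of valuation rings, and modules over them are finitely generated. We write $(R,\fm,k)$ for a local ring, $d$ for its dimension and $U=\Spec R\setminus\{\fm\}$. A module and its sheaf on $U$ are denoted by the same letter, and $M^*=\Hom_R(M,R)$. A Cohen--Macaulay local ring is a {\em hypersurface} if its embedding dimension is at most $d+1$. Equivalently, its completion is a quotient of a regular local ring by a principal ideal.

\section{Preliminaries}
From here through Theorem \ref{thB}, $R$ is an excellent normal Cohen--Macaulay local ring of dimension $d\geq4$, with canonical module $\omega$ and infinite residue field $k$.

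The conflations of $\CM(R)$ are the short exact sequences with terms in $\CM(R)$. The kernel of a surjection between objects of $\CM(R)$ lies in $\CM(R)$, and $(-)^\vee=\Hom_R(-,\omega)$ is an exact duality of $\CM(R)$. For a module $M$ of depth at least three over any local ring we have
\begin{equation}\label{depth}
\Gamma(U,M)=M,\qquad H^1(U,M)=0.
\end{equation}
The module $\omega$ is isomorphic to an ideal of $R$. Hence
\begin{equation}\label{rk1}
y(z)z'=y(z')z\qquad\text{for all } y\in\omega^*,\ z,z'\in\omega.
\end{equation}
Let $\ft=\sum_{y\in\omega^*}y(\omega)$ be the trace ideal of $\omega$ (see \cite{HHS}). A prime $\fp$ contains $\ft$ if and only if $\omega_\fp$ is not free. So $\ft\subseteq\fm$ if and only if $R$ is not Gorenstein, and $\ft$ lies in no prime of height at most one.

\begin{definition}
We call $\CM(R)$ {\em sparse} if, for every integer $e$, it has fewer than $|k|$ isomorphism classes of objects of rank $e$.
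\end{definition}

\begin{definition}
A statement about $t\in R^n$ holds for {\em very general} $t$ if there is a set of fewer than $|k|$ nonzero polynomials in $k[T_1,\dots,T_n]$ such that the statement holds whenever none of them vanishes at the residue $\bar t\in k^n$. If $H$ is a module with given generators $f_1,\dots,f_n$, a {\em very general element} of $H$ is $\sum t_if_i$ with $t$ very general.
\end{definition}

\begin{lemma}\label{vg}
The following hold.
\begin{itemize}
\item[(1)] $k^n$ is not the union of the zero sets of fewer than $|k|$ nonzero polynomials. Hence finitely many statements that hold for very general $t$ hold simultaneously for some $t$.
\item[(2)] If $H'$ is a proper submodule of $H$, then a very general element of $H$ is not in $H'$.
\end{itemize}
\end{lemma}
\begin{proof}
$(1).$ A nonzero polynomial becomes zero under only finitely many substitutions $T_n=a$. So some $a\in k$ leaves all the given polynomials nonzero, and we use induction on $n$.

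$(2).$ The $t$ with $\sum t_if_i\in H'$ form a proper submodule of $R^n$. By Nakayama's lemma its image in $k^n$ is a proper subspace.
\end{proof}

\subsection{A vanishing theorem}\label{secvan}
Let $Y\rightarrow\Spec R$ be a projective birational morphism with $Y$ integral. If $k$ has characteristic zero, let $Y'\rightarrow Y$ be a resolution of singularities \cite{Hi}. Otherwise let $Y'=Y^+$ be the normalisation of $Y$ in an algebraic closure of its function field; it is an inverse limit of integral schemes finite over $Y$. In both cases $Y'$ is integral, and $Y'\rightarrow\Spec R$ is surjective and universally closed.

For a quasi-coherent sheaf $\mathcal{F}$ on $Y'$ put
\[
H^i_\fm(Y',\mathcal{F})=H^i\big(\mathbf{R}\Gamma_\fm\mathbf{R}\Gamma(Y',\mathcal{F})\big).
\]
If $U'\subseteq Y'$ is the preimage of $U$, there is an exact sequence
\begin{equation}\label{ext}
\Gamma(Y',\mathcal{F})\longrightarrow\Gamma(U',\mathcal{F})\longrightarrow H^1_\fm(Y',\mathcal{F}).
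\end{equation}

\begin{theorem}\label{van}
Let $\cL$ be the pullback to $Y'$ of a globally generated line bundle on $Y$. Then $H^i_\fm(Y',\cL^{-1})=0$ for all $i<d$. In particular $H^i_\fm(Y',\cO)=0$ for all $i<d$.
\end{theorem}
\begin{proof}
This vanishing is known for all line bundles that are big and semiample over $R$. In characteristic zero it is the dual form of \cite[Theorem B]{Mu}. If $k$ has positive characteristic it is Bhatt's theorem \cite{Bh}, in the form given in \cite[Theorem C]{BMP}. Since $Y\rightarrow\Spec R$ is birational, every line bundle is big over $R$.
\end{proof}

\section{Families of conflations}
In this section we show that sparseness forces linear families of conflations to be trivial to first order. We then draw two consequences for the canonical module.

\begin{proposition}\label{KS}
Assume that $\CM(R)$ is sparse. Let $X,N\in\CM(R)$, let $p:F\twoheadrightarrow N$ be a surjection with $F$ free, and let $H\subseteq\Hom_R(X,N)$ be the submodule generated by $f_1,\dots,f_n$. For $f\in H$ consider the conflation
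\[
0\rightarrow L_f\longrightarrow F\oplus X\xrightarrow{(p,f)}N\rightarrow0,
\]
and let $\pi:L_f\rightarrow X$ be the projection. If $f$ is very general, then for every $f'\in H$ there are $\alpha:L_f\rightarrow F$ and $\beta:L_f\rightarrow X$ such that
\begin{equation}\label{eqKS}
f'\pi=p\alpha+f\beta.
\end{equation}
\end{proposition}
\begin{proof}
The modules $L_f$ lie in $\CM(R)$ and all have the same rank, so they fall into fewer than $|k|$ isomorphism classes. Fix a module $M$. It is enough to find a nonzero $h\in k[T]=k[T_1,\dots,T_n]$ such that the conclusion holds for $f=\sum t_if_i$ whenever $h(\bar t)\neq0$ and $L_f\cong M$.

Put $A=\Hom_R(M,F\oplus X)$ and $B=\Hom_R(M,N)$. Let $\Phi:A[T]\rightarrow B[T]$ be composition with $(p,\sum T_if_i)$, and let $Q=\Coker\Phi$. The module $\bigoplus_j\fm^jQ/\fm^{j+1}Q$ is finitely generated over a $k[T]$-algebra of finite type. By generic freeness there is a nonzero $h\in k[T]$ such that it becomes free over $k[T]_h$ after inverting $h$.

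Let $h(\bar t)\neq0$ and $J=(T_1-t_1,\dots,T_n-t_n)$. We claim that
\[
\Tor_1^{R[T]}(Q,R[T]/J)=0.
\]
This group is the Koszul homology $H_1(T-t;Q)=Z_1/B_1$, where $B_1\subseteq Z_1\subseteq Q^n$ are the boundaries and the cycles. By the choice of $h$, the functor $H_1(T-t;-)$ vanishes on each $\fm^jQ/\fm^{j+1}Q$, and hence on each $Q/\fm^jQ$. Thus $Z_1\subseteq B_1+\fm^jQ^n$ for all $j$. By Krull's intersection theorem, $Z_1/B_1$ vanishes after localising at $\fm R[T]+J$. It is a module over the local ring $R[T]/J\cong R$, so it is zero.

The claim gives $\Imm\Phi\cap JB[T]=J\Imm\Phi$. Let $g_0:M\rightarrow L_f$ be an isomorphism, regarded as an element of $A$. Then $\Phi(g_0)\in JB[T]$, so there is $g\in A[T]$ with $g(t)=g_0$ and $\Phi(g)=0$. Differentiating the last equation with respect to $T_i$ and putting $T=t$, we get
\[
f_i\pi g_0+(p,f)\,\frac{\partial g}{\partial T_i}(t)=0.
\]
Composing with $g_0^{-1}$ gives \eqref{eqKS} for $f'=f_i$. The general case follows by linearity.
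\end{proof}

Fix minimal generators $x_1,\dots,x_r$ of $\omega$, and with them the conflation
\begin{equation}\label{pres}
0\rightarrow K\longrightarrow R^r\overset{\varepsilon}{\longrightarrow}\omega\rightarrow0,\qquad \varepsilon(e_i)=x_i.
\end{equation}
Thus $K\in\CM(R)$ has rank $r-1$, and $K\subseteq\fm R^r$.

\begin{corollary}\label{dual}
Assume that $\CM(R)$ is sparse. Let $N\in\CM(R)$, let $H\subseteq N$ be a submodule with given generators, and let $\psi\in H$ be very general. For every $\psi'\in H$ there are maps $a_1,\dots,a_r:\omega\rightarrow N/R\psi$ and $b:N\rightarrow N/R\psi$ such that
\[
\psi'=\sum_i a_i(x_i)+b(\psi)\qquad\text{in } N/R\psi.
\]
\end{corollary}
\begin{proof}
Identify $N$ with $\Hom_R(N^\vee,\omega)$ and apply Proposition \ref{KS} to
\[
L=\Ker\big((\varepsilon,\psi):R^r\oplus N^\vee\rightarrow\omega\big).
\]
We get $\alpha_1,\dots,\alpha_r\in L^*$ and $\beta:L\rightarrow N^\vee$ with
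\[
\pi^\vee(\psi')=\sum_i\alpha_i^\vee(x_i)+\beta^\vee(\psi)\qquad\text{in } L^\vee.
\]
The module $L^\vee$ is the quotient of $\omega^{\oplus r}\oplus N$ by the element $(x_1,\dots,x_r,\psi)$. The projection to $N$ therefore induces $q:L^\vee\rightarrow N/R\psi$, and $q\pi^\vee$ is the canonical surjection. Take $a_i=q\alpha_i^\vee$ and $b=q\beta^\vee$.
\end{proof}

\subsection{Consequences for the canonical module}
In this subsection we assume that $\CM(R)$ is sparse and that $R$ is not Gorenstein. So $r\geq2$ and $\ft\subseteq\fm$.

\begin{proposition}\label{first}
There is $x\in\omega$ such that
\[
\fm\omega\subseteq\ft\omega+Rx.
\]
In particular, $\omega$ is a line bundle on $U$.
\end{proposition}
\begin{proof}
Only finitely many primes of height two contain $\ft$. Choose finitely many nonzero generators of $\fm$ outside these primes. For each such generator $c$ put
\[
N_c=\{(v,z)\in R^r\oplus\omega\mid\varepsilon(v)=cz\}\in\CM(R),
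\]
and let $H_c\subseteq N_c$ be generated by the elements $(ce_i,x_i)$. By Lemma \ref{vg} we can choose $t\in R^r$ such that, with $x=\varepsilon(t)$:
\begin{itemize}
\item[(i)] $t_1$ is a unit;
\item[(ii)] $x$ generates $\omega_\fp$ for every prime $\fp$ of height one containing one of the elements $c$;
\item[(iii)] for every $c$, the conclusion of Corollary \ref{dual} holds for $(ct,x)\in H_c$.
\end{itemize}
By (i) we may change the basis of $R^r$, for the length of this proof, so that $t=e_1$ and $x=x_1$. Put $W=\omega/Rx$, a Cohen--Macaulay module of dimension $d-1$. Fix $c$, and write $N=N_c$ and $\psi=(ce_1,x)$. We must show that $cW\subseteq\ft W$.

First we show that $b(\psi)\in cW$ for every $b:N\rightarrow W$. Let $y\in\omega^*$ and $z=\varepsilon(v)\in\omega$. By \eqref{rk1}, the pair $(y(z)e_1-y(x)v,0)$ lies in $N$, and
\[
y(z)\psi-y(x)(cv,z)=c\,\big(y(z)e_1-y(x)v,\,0\big).
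\]
Also by \eqref{rk1}, $y(x)$ annihilates $W$. Applying $b$ we get $y(z)b(\psi)\in cW$, and so $\ft\,b(\psi)\subseteq cW$. By (ii), $c$ is regular on $W$. Hence $W/cW$ is Cohen--Macaulay of dimension $d-2$, and its associated primes have height two and contain $c$. None of them contains $\ft$, by the choice of $c$. Therefore $b(\psi)\in cW$.

The second projection induces $\zeta:N/R\psi\rightarrow W$, which maps the image of $H_c$ onto $W$. Let $W'\subseteq W$ be the sum of the images of the maps $\zeta a$, for all $a:\omega\rightarrow N/R\psi$. By (iii) and the previous paragraph, $W=W'+cW$. So $W=W'$ by Nakayama's lemma.

For $j\geq2$, the $j$-th coordinate of $R^r$ induces $v_j:N/R\psi\rightarrow R$. The equation defining $N$ gives
\[
c\,\zeta a(z)=\sum_{j\geq2}v_ja(z)\,x_j\qquad\text{in } W
\]
for all $a:\omega\rightarrow N/R\psi$ and $z\in\omega$. Here $v_ja\in\omega^*$, so $v_ja(z)\in\ft$. Thus $cW=cW'\subseteq\ft W$, as required.

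Finally, suppose that a prime $\fp\neq\fm$ contains $\ft$. Localising $\fm W\subseteq\ft W$ gives $W_\fp=0$. Then $\omega_\fp=R_\fp x$ is free, a contradiction.
\end{proof}

It follows that \eqref{pres} restricts to an exact sequence of vector bundles on $U$. We write $\omega^j$ for the tensor powers of the line bundle $\omega$ on $U$. Note that $\Gamma(U,\omega^{-1})=\omega^*$ and $\Gamma(U,K\otimes\omega^{-1})=\Hom_R(\omega,K)$.

Let $0\neq y\in\omega^*$ and let $D\subseteq U$ be its zero scheme. For $M=R$ and for $M=K$, the sequence
\[
0\rightarrow M\overset{y}{\longrightarrow}M\otimes\omega^{-1}\longrightarrow(M\otimes\omega^{-1})|_D\rightarrow0
\]
is exact on $U$. By \eqref{depth}, the restriction map
\begin{equation}\label{lift}
\Hom_R(\omega,M)\longrightarrow\Hom_D(\omega|_D,M|_D)\quad\text{is surjective.}
\end{equation}

For $y\in\omega^*$ and $i<j$, the Koszul relation
\[
\sigma_{ij}(y)=y(x_j)e_i-y(x_i)e_j
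\]
belongs to $K$, by \eqref{rk1}.

\begin{proposition}\label{second}
There is a nonzero $y\in\omega^*$, with zero scheme $D\subseteq U$, having the following property. For all $y'\in\omega^*$ and all $i<j$ there are $\theta_1,\dots,\theta_r\in\Hom_R(\omega,K)$ such that
\[
\sigma_{ij}(y')=\sum_l\theta_l(x_l)\qquad\text{in }\Gamma(D,K|_D).
\]
\end{proposition}
\begin{proof}
Let $N=\bigoplus_{i<j}K$ and let $H$ be the image of $\sigma=(\sigma_{ij}):\omega^*\rightarrow N$. Apply Corollary \ref{dual} to $\psi=\sigma(y)$, with $y\in\omega^*$ very general. On $U$, the section $\psi$ is the product of $y$ with a section of $N\otimes\omega$, so $\psi|_D=0$. Hence $(N/R\psi)|_D=N|_D$, and $b(\psi)|_D=0$ for every $b:N\rightarrow N/R\psi$. We obtain
\[
\sigma(y')|_D=\sum_l a_l(x_l)
\]
with maps $a_l:\omega|_D\rightarrow N|_D$. By \eqref{lift}, the $(i,j)$-component of $a_l$ lifts to a map $\theta_l:\omega\rightarrow K$.
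\end{proof}

\section{The Gorenstein property}
In this section we prove that sparseness implies that $R$ is Gorenstein. The third family consists of the maps $\omega^{\oplus(r-1)}\rightarrow K$, and we study it by means of valuations.

Assume that $R$ is not Gorenstein and that $\omega$ is a line bundle on $U$. Let $\fp\in U$, and let $\kappa$ be its residue field. Choose a valuation ring $(V,\fn)$ of $\kappa$ dominating $R/\fp$. We identify $\omega\otimes\kappa$ with $\kappa$ in such a way that the image of $\omega$ generates the $V$-module $V$. Then the images of $x_1,\dots,x_r$ lie in $V$, and one of them is a unit.

Fix a surjection $p:F\twoheadrightarrow K$ with $F$ free. For $\varphi:\omega^{\oplus(r-1)}\rightarrow K$ put
\[
L=\Ker\big((p,\varphi):F\oplus\omega^{\oplus(r-1)}\rightarrow K\big).
\]
Since $K_\fp$ is free, $L\otimes\kappa$ is the kernel of $(p,\varphi)\otimes\kappa$.

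\begin{lemma}\label{key}
Let $u\in V^{r-1}$ satisfy $(\varphi\otimes\kappa)(u)=0$, so that $(0,u)\in L\otimes\kappa$. Then $\alpha(0,u)\in\fn$ for every $\alpha\in L^*$.
\end{lemma}
\begin{proof}
Identify $\omega$ with an ideal and let $Y\rightarrow\Spec R$ be its blow-up, which is an isomorphism over $U$. Let $Y'$ and $U'$ be as in Section \ref{secvan}, let $E=Y'\times_R\Spec k$, and let $\cL$ be the pullback to $Y'$ of the line bundle $\omega\cO_Y$. The sections $x_1,\dots,x_r$ generate $\cL$ and give an exact sequence of vector bundles
\[
0\rightarrow\cK\longrightarrow\cO^r\longrightarrow\cL\rightarrow0.
\]
Put $\cA=(F\otimes\cO)\oplus\cL^{\oplus(r-1)}$.

The entries of $p:F\rightarrow R^r$ lie in $\fm$. Each entry of $\varphi:\omega^{\oplus(r-1)}\rightarrow R^r$ is multiplication by a fraction which maps $\omega$ into $\fm$, and hence maps $\omega\cO_Y$ into $\fm\cO_Y$. So $(p,\varphi)$ defines a morphism $\Psi:\cA\rightarrow\cK$ whose restriction to $E$ is zero. It is surjective on $U'$ and $Y'$ is integral, so its dual is injective. Define $\cQ$ by the exact sequence
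\[
0\rightarrow\cK^*\overset{\Psi^*}{\longrightarrow}\cA^*\longrightarrow\cQ\rightarrow0.
\]
Then $\cQ|_{U'}$ is the pullback of $L^*$, and $\cQ|_E=\cA^*|_E$.

We first extend $\alpha$ across $E$. As $d\geq4$, Theorem \ref{van} gives
\[
H^i_\fm(Y',\cO)=H^i_\fm(Y',\cL^{-1})=0\qquad\text{for } i\leq3.
\]
Thus $H^1_\fm(Y',\cA^*)=0$. The exact sequence $0\rightarrow\cL^{-1}\rightarrow\cO^r\rightarrow\cK^*\rightarrow0$ shows that $H^2_\fm(Y',\cK^*)=0$. Hence $H^1_\fm(Y',\cQ)=0$, and by \eqref{ext} the pullback of $\alpha$ to $U'$ extends to a section $\widetilde\alpha\in\Gamma(Y',\cQ)$. Its restriction to $E$ is a section of $(F^*\otimes\cO_E)\oplus(\cL^{-1}|_E)^{\oplus(r-1)}$.

Next we show that every section $s$ of $\cL^{-1}|_E$ vanishes at every point of $E$. Suppose that $s$ is nonzero at some point, and choose $i$ such that $x_i$ is also nonzero there. The section $s$ comes from the closed fibre $E_1$ of an integral scheme $Y_1$ that is proper and surjective over $\Spec R$: take $Y_1=Y'$ in characteristic zero, and a suitable finite cover of $Y$ otherwise. The function $sx_i$ on the proper $k$-scheme $E_1$ is nonzero at a point, so it is invertible on a connected component. In the Stein factorisation $Y_1\rightarrow\Spec R_1\rightarrow\Spec R$, this component is the fibre over a maximal ideal $\fm_1$ of $R_1$. By properness, $x_i$ generates the line bundle on the whole preimage of $\Spec(R_1)_{\fm_1}$. Since $R$ is normal, going-down shows that this preimage maps onto $\Spec R$. So $x_i$ generates $\omega$ on $U$. Then $\omega\cong R$ by \eqref{depth}, a contradiction.

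Now choose a point of $Y'$ over $\fp$, and a valuation ring $(V',\fn')$ of its residue field extending $V$. By the valuative criterion we get a morphism $\Spec V'\rightarrow Y'$, which sends the closed point into $E$. The pullback of $\cL$ is the $V'$-module generated by the image of $\omega$, so $(0,u)\in\cA\otimes V'$. Lift the pullback of $\widetilde\alpha$ to an element $a\in\cA^*\otimes V'$. Then $\alpha(0,u)=a(0,u)$. Modulo $\fn'$, the element $a$ is the value of $\widetilde\alpha|_E$ at a point of $E$, and its components in $\cL^{-1}$ are zero by the previous paragraph. Therefore $\alpha(0,u)\in\fn'\cap\kappa=\fn$.
\end{proof}

By \eqref{pres} we have $\det K\cong\omega^{-1}$ on $U$. So the determinant of a map $\omega^{\oplus(r-1)}\rightarrow K$ is a section of $\omega^{-r}$.

\begin{proposition}\label{third}
Assume that $\CM(R)$ is sparse and that $R$ is not Gorenstein. Let $x$ and $y$ be as in Propositions \ref{first} and \ref{second}. There is a map $\varphi:\omega^{\oplus(r-1)}\rightarrow K$ such that the sections $x$, $y$ and $\det\varphi$ have no common zero on $U$.
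\end{proposition}
\begin{proof}
Choose $\varphi$ satisfying the conclusion of Proposition \ref{KS} for the module $H=\Hom_R(\omega^{\oplus(r-1)},K)$. Suppose that $\fp\in U$ is a common zero, and let $\kappa$ and $V$ be as above. Our identification $\omega\otimes\kappa=\kappa$ also identifies $\omega^*\otimes\kappa$ with $\kappa$. Write $\fm V=\mu V$, with $\mu\neq0$.

Since $x$ vanishes at $\fp$, Proposition \ref{first} gives $\fm V=\ft V$. In other words, the image of $\omega^*$ in $\kappa$ generates $\mu V$.

Let $\Lambda$ be the kernel of $(x_1,\dots,x_r):V^r\rightarrow V$. As some $x_i$ is a unit, $\Lambda$ is a free direct summand of $V^r$ of rank $r-1$, generated by the vectors $x_je_i-x_ie_j$. Moreover $K\otimes\kappa=\Lambda\otimes\kappa$. Since $K\subseteq\fm R^r$, we have
\begin{equation}\label{pF}
p(F\otimes V)\subseteq\mu\Lambda.
\end{equation}
Each $\theta\in\Hom_R(\omega,K)$ gives a vector $\bar\theta=(\theta\otimes\kappa)(1)\in K\otimes\kappa$. Its entries come from $\omega^*$, so $\bar\theta\in\mu\Lambda$. The images of the elements $\sigma_{ij}(y')$, for $y'\in\omega^*$, generate $\mu\Lambda$. Since $y$ vanishes at $\fp$, Proposition \ref{second} now shows that
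\begin{equation}\label{gen}
\text{the vectors $\bar\theta$ generate the $V$-module $\mu\Lambda$.}
\end{equation}

The map $\varphi$ induces a map $V^{r-1}\rightarrow\mu\Lambda$ between free modules of the same rank, and its determinant is zero. Since $V$ is a valuation ring, there is a vector $u\in V^{r-1}$ in its kernel with some coordinate $u_j$ a unit. For the same reason there is a surjective linear form $\lambda:\mu\Lambda\rightarrow V$ vanishing on its image. Extend $\lambda$ to $K\otimes\kappa$. By \eqref{gen} we can choose $\theta$ such that $\lambda(\bar\theta)$ is a unit.

Let $\varphi'\in H$ be equal to $\theta$ on the $j$-th summand and zero on the others. By the choice of $\varphi$ we can write $\varphi'\pi=p\alpha+\varphi\beta$. Evaluating at $(0,u)\in L\otimes\kappa$ and applying $\lambda$, we get
\[
u_j\,\lambda(\bar\theta)=\lambda\big(p(\alpha(0,u))\big).
\]
The left-hand side is a unit of $V$. By Lemma \ref{key}, all coordinates of $\alpha(0,u)\in F\otimes\kappa$ lie in $\fn$. So the right-hand side lies in $\fn$ by \eqref{pF}, a contradiction.
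\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{Gor}
If $\CM(R)$ is sparse, then $R$ is Gorenstein.
\end{theorem}
\begin{proof}
Suppose not. Let $x$, $y$ and $\varphi$ be as in Proposition \ref{third}, let $\delta=\det\varphi$, and let $D\subseteq U$ be the zero scheme of $y$. Then $D$ is the punctured spectrum of the local ring $A=R/y(\omega)$. Since $y(\omega)\cong\omega$, this ring has depth $d-1\geq3$. By \eqref{depth},
\[
\Gamma(D,\cO_D)=A,\qquad H^1(D,\cO_D)=0.
\]
By \eqref{lift} every section of $\omega^{-1}|_D$ comes from $\omega^*$. As $\ft\subseteq\fm$, it follows that
\begin{equation}\label{nonunit}
\sum_is_ix_i\in\fm A\qquad\text{for all } s_1,\dots,s_r\in\Gamma(D,\omega^{-1}|_D).
\end{equation}

The sections $x^r$ and $\delta$ have no common zero on $D$. So their Koszul complex
\[
0\rightarrow\cO_D\longrightarrow(\omega^{-r}\oplus\omega^{r})|_D\xrightarrow{(x^r,\,\delta)}\cO_D\rightarrow0
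\]
is exact. Taking global sections we can write $1=ax^r+b\delta$ in $A$. By \eqref{nonunit}, the element $ax^r=(ax^{r-1})x$ lies in $\fm A$. Thus $b\delta$ is a unit, and $\delta$ has no zero on $D$.

Hence $\varphi|_D$ is an isomorphism. Restricting \eqref{pres} to $D$ and tensoring with $\omega^{-1}$, we obtain an exact sequence
\[
0\rightarrow\cO_D^{\,r-1}\longrightarrow(\omega^{-1}|_D)^{\oplus r}\xrightarrow{(x_1,\dots,x_r)}\cO_D\rightarrow0.
\]
It stays exact on global sections, and this contradicts \eqref{nonunit}.
\end{proof}

\begin{remark}
The results of Section 3 hold also for $d=3$. The assumption $d\geq4$ has been used twice: for the vanishing of $H^3_\fm(Y',\cL^{-1})$ in Lemma \ref{key}, and for the vanishing of $H^1(D,\cO_D)$ in Theorem \ref{Gor}.
\end{remark}

\section{Hypersurfaces}
In this section we finish the proofs of Theorems A and B. For rings of finite CM type the next proposition is Herzog's theorem \cite{He}. For sparse categories we use a count of parameters, in the manner of Tits' argument for quivers.

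\begin{proposition}\label{hyp}
If $R$ is Gorenstein and $\CM(R)$ is sparse, then $R$ is a hypersurface.
\end{proposition}
\begin{proof}
The stable category of $\CM(R)$ is triangulated and is equivalent to the singularity category of $R$ \cite{Bu}. Let $Z$ be the $d$-th syzygy of $k$. It corresponds to $k[-d]$, so $\sHom(M,Z[i])$ is a finite-dimensional $k$-vector space for all $M\in\CM(R)$ and $i\in\mathbb{Z}$. Put $b_i=\dim_k\sHom(Z,Z[i])$. For $i>d$ this is the $i$-th Betti number of $k$. Since $Z$ is locally free on $U$, Auslander--Reiten duality \cite[Lemma 3.10]{Y} gives $b_i=b_{d-1-i}$ for all $i$.

Fix $n$, and a module representing $Z[n]$. Each $\xi\in\sHom(Z[n],Z[1])$ is the class of a conflation
\[
0\rightarrow Z\longrightarrow M_\xi\overset{v}{\longrightarrow}Z[n]\rightarrow0,
\]
and the rank of $M_\xi$ does not depend on $\xi$. Let $M$ be one of the modules $M_\xi$. The associated triangle shows that $\dim\sHom(M,Z[n])\leq b_0+b_n$. It also shows that the kernel of
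\[
v^*:\sHom(Z[n],Z[1])\longrightarrow\sHom(M_\xi,Z[1])
\]
contains $\xi$ and has dimension at most $b_0$. So the set of all $\xi$ with $M_\xi\cong M$ is contained in the image of the second projection from
\[
\{(v,\xi)\mid v\in\sHom(M,Z[n]),\ \dim\Ker v^*\leq b_0,\ \xi v=0\}.
\]
Since composition is $k$-bilinear, these conditions define a locally closed subscheme of an affine space over $k$, of dimension at most $b_n+2b_0$. By sparseness and Lemma \ref{vg} we conclude that
\[
b_{n+d-2}=b_{1-n}=\dim\sHom(Z[n],Z[1])\leq b_n+2b_0
\]
for all $n$. As $d>2$, the Betti numbers of $k$ grow at most linearly. By Gulliksen's theorem \cite{Gu}, polynomial growth of these numbers implies that $R$ is a complete intersection.

Suppose that its codimension $c$ is at least two. The algebra $\mathcal{E}=\bigoplus_i\Ext^i_R(k,k)$ is a finitely generated free module over a central polynomial subalgebra $k[\chi_1,\dots,\chi_c]$ with generators of degree two \cite[Section 10.2]{Av}. A nonzero linear form $\chi$ in the $\chi_i$ defines an element of $\sHom(Z[-1],Z[1])$, and hence a module $M_\chi$ as above. Since $\chi$ is regular on $\mathcal{E}$, the graded $\mathcal{E}$-module $\bigoplus_i\Ext^i_R(M_\chi,k)$ agrees in high degrees with a shift of $\mathcal{E}/\chi\mathcal{E}$. As $c\geq2$, the linear forms that annihilate this module in all high degrees are exactly the multiples of $\chi$. So $M_\chi$ determines the line $k\chi$. This gives $|k|$ pairwise non-isomorphic modules of the same rank, a contradiction. Hence $c\leq1$.
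\end{proof}

\begin{theorem}\label{thB}
Let $R$ be an excellent normal Cohen--Macaulay local ring with a canonical module and with infinite residue field $k$. If $\dim R\geq4$ and $R$ is not a hypersurface, then for some integer $e$ there are at least $|k|$ isomorphism classes of indecomposable maximal Cohen--Macaulay $R$-modules of rank $e$.
\end{theorem}
\begin{proof}
An object of $\CM(R)$ of rank $e$ is a direct sum of at most $e$ indecomposable objects, each of rank at most $e$. So if the conclusion fails, then $\CM(R)$ is sparse. By Theorem \ref{Gor} and Proposition \ref{hyp}, $R$ is then a hypersurface.
\end{proof}

We now drop the standing assumptions of Section 2.

\begin{theorem}\label{thA}
Let $R$ be an excellent Cohen--Macaulay local ring with a canonical module, and let $\dim R\geq4$. If $R$ has finite CM type, or if $R$ has countable CM type and uncountable residue field, then $R$ is a hypersurface.
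\end{theorem}
\begin{proof}
In the first case $R$ has at most an isolated singularity \cite{HL1}. In the second case its singular locus has dimension at most one \cite[Theorem 1.3]{HL2}. In both cases $R$ is normal by Serre's criterion. If $k$ is infinite, the result follows from Theorem \ref{thB}.

It remains to treat finite CM type with $k$ finite, for which we use the ascent argument of Wiegand \cite{Wi}. Finite CM type ascends from an excellent Cohen--Macaulay local ring to its completion \cite{LW1}, so we may assume that $R$ is complete. Let $S$ be its strict henselisation. This is an excellent \cite{Gr} Cohen--Macaulay local ring with a canonical module and infinite residue field. It has the same dimension and embedding dimension as $R$. So it suffices to show that $S$ has finite CM type.

The ring $S$ is a directed union of finite \'etale local $R$-algebras $R_i$. Every $M\in\CM(S)$ is isomorphic to $S\otimes_{R_i}M_i$ for some $i$ and some $M_i\in\CM(R_i)$. Then $M_i\in\CM(R)$, and by separability $M_i$ is a direct summand of $R_i\otimes_RM_i$. Hence $\CM(S)=\add(S\otimes_RX)$, where $X$ is an additive generator of $\CM(R)$. The Krull--Schmidt theorem holds over the henselian ring $S$, so $S$ has finite CM type.
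\end{proof}

\begin{corollary}\label{class}
Let $R$ be a complete Cohen--Macaulay local ring with coefficient field $\mathbb{C}$, of dimension $d\geq4$ and not regular. Then $R$ has countable CM type if and only if
\[
R\cong\mathbb{C}[[u,v,z_2,\dots,z_d]]/(g(u,v)+z_2^2+\cdots+z_d^2),
\]
where $g$ is one of the following:
\begin{align*}
&A_n:\ u^2+v^{n+1}\ \ (n\geq1), && D_n:\ u^2v+v^{n-1}\ \ (n\geq4),\\
&E_6:\ u^3+v^4, && E_7:\ u^3+uv^3,\qquad E_8:\ u^3+v^5,\\
&A_\infty:\ u^2, && D_\infty:\ u^2v.
\end{align*}
It has finite CM type if and only if it is of this form with $g$ of type $A_n$, $D_n$, $E_6$, $E_7$ or $E_8$.
\end{corollary}
\begin{proof}
For hypersurfaces this is the classification in \cite{BGS, Kn}. By Theorem \ref{thA} there are no other rings to consider.
\end{proof}

\begin{corollary}\label{BT}
Let $R$ be a complete Cohen--Macaulay isolated singularity with coefficient field $\mathbb{C}$, of dimension at least four.
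\begin{itemize}
\item[(1)] If $R$ has countable CM type, then it has finite CM type.
\item[(2)] If $R$ does not have finite CM type, then for infinitely many integers $e$ there are infinitely many isomorphism classes of indecomposable maximal Cohen--Macaulay modules of rank $e$.
\end{itemize}
\end{corollary}
\begin{proof}
$(1).$ The singularities $A_\infty$ and $D_\infty$ are not isolated, so this follows from Corollary \ref{class}.

$(2).$ By $(1)$ there are uncountably many indecomposable objects in $\CM(R)$, and hence infinitely many of the same rank. Leuschke and Wiegand \cite{LW2} proved the following analogue of a theorem of Smal\o: over a complete Cohen--Macaulay isolated singularity with algebraically closed coefficient field, if there are infinitely many indecomposable maximal Cohen--Macaulay modules of some multiplicity, then the same is true for a larger multiplicity. Since $R$ is a domain, multiplicity is proportional to rank, and the result follows by induction.
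\end{proof}

\end{document}
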